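# The generalized Hodge conjecture for threefolds of Kodaira dimension zero with $p_g=0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Grothendieck's generalized Hodge conjecture for every smooth complex projective threefold of Kodaira dimension zero with $p_g=0$. For any involution of a Calabi–Yau threefold with a fixed point, we also prove it for the eigenspace of $H^3$ not containing the holomorphic form. We deduce the Hodge conjecture for fourfolds covered by threefolds with $\kappa=0$ and $p_g=0$, and the generalized Bloch conjecture for all involutions of Calabi–Yau complete intersection threefolds in projective space. The cycles come from positive-dimensional Noether–Lefschetz loci. An Ax–Schanuel theorem shows that their Abel–Jacobi invariants vary.

## 1. Introduction

Varieties are defined over $\mathbb C$, and singular cohomology has rational coefficients unless stated otherwise. We write $N^1H^k(Y)$ for the classes that vanish on a dense Zariski open subset of $Y$, and $A_0(Y)$ for the Chow group of zero-cycles of degree zero. A *Calabi–Yau threefold* is a smooth projective threefold with trivial canonical bundle and $b_1=0$.

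Let $Y$ be a smooth projective threefold with $p_g(Y)=0$. The generalized Bloch conjecture predicts that $\mathrm{CH}_0(Y)$ is supported on a surface. By Bloch–Srinivas [BS], this would imply
$$H^3(Y)=N^1H^3(Y).\tag{1}$$
Equivalently, the Abel–Jacobi map from algebraically trivial one-cycles to the intermediate Jacobian would be surjective. Equality (1) is Grothendieck's generalized Hodge conjecture [Gro] for $Y$, since all other cases of that conjecture on a threefold follow from the Lefschetz theorems. The analogue of (1) for surfaces is the Lefschetz $(1,1)$ theorem. For threefolds, (1) is a long-standing open problem.

### Previous results

Equality (1) is known for uniruled threefolds, that is, when $\kappa(Y)=-\infty$ (see [BS, St]). In Kodaira dimension zero, the results I know concern particular constructions:

- Kummer threefolds (Bloch–Srinivas [BS]);
- a family of intersections of four quadrics with an involution (Bardelli [Bar]; see also Peters [Pe]);
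- quintic threefolds with an involution (Voisin [V1]);
- quotients of multiple double covers of projective space by groups of covering transformations (Hu [Hu1, Hu2], in all dimensions).

Voisin [V4] developed a method that passes from the generalized Hodge conjecture to the generalized Bloch conjecture in families of complete intersections. Proofs of Bloch's conjecture for surfaces with $p_g=0$, and of the generalized Hodge conjecture for CM abelian varieties, have recently been announced [OAI]. We do not use them.

### New results

Hu's argument in [Hu2], our starting point, depends on Fano intermediate covers. The next two theorems assume no projective model and no auxiliary geometry.

**Theorem A.** *Let $Y$ be a smooth projective threefold with $\kappa(Y)=0$ and $p_g(Y)=0$. Then $H^3(Y)=N^1H^3(Y)$. Hence the generalized Hodge conjecture holds for $Y$ in all degrees.*

**Theorem B.** *Let $X$ be a Calabi–Yau threefold, and let $\iota$ be an involution of $X$ with at least one fixed point. Let $\sigma=\pm1$ be the sign by which $\iota$ acts on $H^{3,0}(X)$. Then the $(-\sigma)$-eigenspace of $\iota$ on $H^3(X)$ is contained in $N^1H^3(X)$.*

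Say that a variety $W$ is *covered* by threefolds of some kind if there is a smooth projective family $\mathcal Y\to T$ of such threefolds and a dominant morphism $\mathcal Y\to W$ that is generically finite on the fibres. The next statement extends the theorem of Conte–Murre on uniruled fourfolds [CM].

**Corollary C.** *Let $W$ be a smooth projective $n$-fold covered by threefolds with $\kappa\le0$ and $p_g=0$. Then $H^n(W)=N^1H^n(W)$. If $n=4$, the rational Hodge conjecture holds for $W$.*

**Theorem D.** *Let $X\subset\mathbb P^N$ be any smooth Calabi–Yau complete intersection threefold, and let $\iota$ be any involution of $X$. Then $\iota$ acts on $A_0(X)$ by the same sign as on $H^{3,0}(X)$.*

Theorem D comes from a criterion, Proposition 6.2, which also applies in toric and flag varieties.

I do not prove the generalized Bloch conjecture for every threefold in Theorem A. When $h^{1,0}=h^{2,0}=0$, we obtain its cohomological form. This reduces the conjecture for such a threefold to the nilpotence of homologically trivial correspondences (Corollary 6.1).

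### The method

Let $X$ be a minimal model of $Y$, with $h^{1,0}=0$, and let $S$ move in a very ample linear system $|L|$. For a vanishing class on $S$ to have type $(1,1)$ is $h^0(K_X+L)$ conditions. Riemann–Roch gives
$$\dim|L|-h^0(K_X+L)=2\chi(\mathcal O_X)-1\ge1.$$
So one expects positive-dimensional Noether–Lefschetz loci, and hence families of curves in $X$. Using such loci for the generalized Hodge conjecture is an idea of Voisin [V1, V2]. Noether–Lefschetz loci also underlie the work of Voisin [V3] and Totaro [To] on the integral Hodge conjecture.

The difficulty is to show, for an arbitrary $X$, that these loci exist and that their Abel–Jacobi images generate the intermediate Jacobian. We prove both at once. We compute the monodromy of the relative cohomology $H^3(X,S)$ and apply the Ax–Schanuel theorem of [BCFN] to it. The use of Ax–Schanuel to force Hodge loci to have the expected dimension comes from Baldi–Klingler–Ullmo, Eterović–Scanlon and Khelifa–Urbanik [BKU, ES, KU].

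## 2. Preliminaries

We use standard Hodge theory freely, including semisimplicity, the global invariant cycle theorem and the theorem of the fixed part [D1]. Recall that $N^1H^k(Y)$ is the Gysin image of $H^{k-2}(\widetilde D)$, where $\widetilde D$ is a resolution of a suitable divisor $D\subset Y$.

**Lemma 2.1.** *Let $Y$ be a smooth projective threefold. Let $\eta$ be a closed $(2,1)$-form whose class is orthogonal to $N^1H^3(Y)$ under cup product. Let $\Pi_\eta$ be the set of numbers $\int_\Gamma\eta$, where $\Gamma$ is a rational $3$-chain whose boundary is an algebraic one-cycle with rational coefficients. Then $\Pi_\eta$ is countable.*

*Proof.* The group $H_3(Y)$ is countable, and so is the group of one-cycles modulo algebraic equivalence. It therefore suffices to show that an algebraically trivial cycle bounds a chain on which $\eta$ integrates to zero.

Write the cycle as $\mathcal D_t-\mathcal D_{t'}$, where $\mathcal D$ is a family of one-cycles over a smooth connected projective curve $T$. Take the chain swept out along a path from $t'$ to $t$. The integral of $\eta$ over this chain equals the integral of the holomorphic one-form $\mathcal D^*\eta$ along the path. Since $\mathcal D_*H^1(T)\subset N^1H^3(Y)$, the class of $\mathcal D^*\eta$ is orthogonal to $H^1(T)$. Thus $\mathcal D^*\eta=0$. ∎

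We need two further results.

**Theorem 2.2** (Deligne [D2, Lemme 4.4.2$^s$]). *Let $V$ be a complex vector space with a nondegenerate symmetric form. Let $K\subset O(V)$ be the Zariski closure of a group generated by reflections in nonisotropic vectors. Suppose these vectors span $V$ and lie in one $K$-orbit. Then $K$ is finite or $K=O(V)$.*

A connected algebraic group is *sparse* if no proper connected analytic subgroup is Zariski dense. A connected linear group with $\mathfrak g=[\mathfrak g,\mathfrak g]$ is sparse. Indeed, a Zariski dense Lie subalgebra $\mathfrak h$ satisfies $[\mathfrak h,\mathfrak h]=[\mathfrak g,\mathfrak g]$ by [Bo, Corollary 7.9].

**Theorem 2.3** (Blázquez-Sanz–Casale–Freitag–Nagloo [BCFN, Theorem A]). *Let $\mathbf G$ be sparse. Let $\mathcal P\to B$ be an algebraic principal $\mathbf G$-bundle with a flat algebraic connection whose Galois group is $\mathbf G$. Let $\mathcal N\subset\mathcal P$ be an irreducible algebraic subvariety, and let $\Sigma$ be an irreducible analytic germ contained in $\mathcal N$ and in a horizontal leaf. If*
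$$\dim\mathcal N<\dim\Sigma+\dim\mathbf G,$$
*then $\Sigma$ projects into an irreducible subvariety $T\subset B$ on which the Galois group is a proper subgroup of $\mathbf G$.*

The Galois group is an algebraic subgroup containing the monodromy group. So it equals $\mathbf G$ whenever the monodromy is Zariski dense. Likewise, the conclusion implies that the monodromy of the smooth locus of $T$ is not Zariski dense.

## 3. A linear system with enough parameters

We treat two situations together.

**(I)** $X$ is a projective threefold with terminal singularities, $K_X\sim_{\mathbb Q}0$, and $H^1(\mathcal O_X)=H^3(\mathcal O_X)=0$. Put $\iota=\mathrm{id}$, $\varepsilon=+1$ and $Z=\operatorname{Sing}X$. The set $Z$ is finite. It is nonempty, because $\chi(\mathcal O_X)\ge1$, whereas a smooth threefold with $K\equiv0$ has $\chi(\mathcal O)=0$.

**(II)** $X$ is a Calabi–Yau threefold, and $\iota$ is an involution that preserves the holomorphic $3$-form and has nonempty fixed locus $Z$. Put $\varepsilon=-1$. At a fixed point $\iota$ has eigenvalues $(1,-1,-1)$, so $Z$ is a smooth, possibly disconnected, curve.

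Let $G=\langle\iota\rangle$. A superscript $\varepsilon$ denotes the $\varepsilon$-eigenspace of $\iota$. Let $\widetilde X\to X$ be a projective resolution that is an isomorphism over the smooth locus. In both situations $H^1(\widetilde X)=0$ and $H^{3,0}(\widetilde X)^\varepsilon=0$.

**Theorem 3.1.** *In both situations, $H^3(\widetilde X)^\varepsilon\subset N^1H^3(\widetilde X)$.*

The proof occupies this section and the next.

Let $\pi:X\to Q=X/G$ be the quotient and fix a very ample $\mathcal O_Q(1)$. Put $L=\pi^*\mathcal O_Q(m)$ with $m\gg0$. Let
$$B\subset\mathbb P\big(H^0(X,L)^G\big)$$
be the dense open set of smooth surfaces $S=S_b$ that avoid $Z$ in (I), or meet $Z$ transversally in (II). We also regard $S$ as a surface in $\widetilde X$. By Kawamata–Viehweg vanishing, $S$ is connected and $H^1(S)=H^3(S)=0$.

The image of $H^2(\widetilde X)$ in $H^2(S)$ is a sub-Hodge structure containing an ample class. So there is an orthogonal decomposition
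$$H^2(S_b)^\varepsilon=\operatorname{im}H^2(\widetilde X)^\varepsilon\oplus V_b.$$
The spaces $V_b$ consist of primitive classes and form a polarized variation of Hodge structure $V$ on $B$. The residue sequence on $\widetilde X$, together with $H^{3,0}(\widetilde X)^\varepsilon=0$ and rationality of the singularities of $X$, gives
$$V_b^{2,0}\cong H^0(X,\omega_X\otimes L)^\varepsilon.\tag{2}$$
Write $d=\dim B$ and $p=\dim V_b^{2,0}$.

**Lemma 3.2.** *For $m\gg0$ we have $p\ge3$ and $d\ge p+1$.*

*Proof.* By (2), $p$ tends to infinity with $m$.

In (I), Serre vanishing, rationality of the singularities and Serre duality give
$$d+1=\chi(\widetilde X,L),\qquad p=-\chi(\widetilde X,L^{-1}).$$
Since $K_{\widetilde X}\cdot L^2=K_X\cdot L^2=0$, Riemann–Roch gives
$$d+1-p=2\chi(\mathcal O_{\widetilde X})-\tfrac12K_{\widetilde X}\cdot L^2=2+2h^{2,0}(\widetilde X)\ge2.$$

In (II), $\omega_X\cong\mathcal O_X$ equivariantly, so $d+1-p$ is the trace of $\iota$ on $H^0(X,L)$. The involution acts trivially on $L|_Z$. By the holomorphic Lefschetz formula, the trace is
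$$\int_Z\frac{\operatorname{ch}(L)\operatorname{td}(Z)}{\operatorname{ch}\big(\bigoplus_j\bigwedge^jN_{Z/X}^\vee\big)}=\tfrac14\deg(L|_Z)+c_0,$$
where $c_0$ is independent of $m$. This tends to infinity because $Z\neq\varnothing$. ∎

The next lemma adapts Green's infinitesimal Torelli theorem [Gre] to our setting.

**Lemma 3.3.** *For $m\gg0$, the differential $T_bB\to\operatorname{Hom}(V_b^{2,0},V_b^{1,1})$ of the period map is injective at every $b\in B$.*

*Proof.* All the vanishing theorems below are applied to fixed sheaves, so the bound on $m$ does not depend on $b$.

*Step 1: the Kodaira–Spencer map is injective.* Let $\mathcal T$ be the tangent sheaf of $X$. Since $X$ is not uniruled, $\operatorname{Aut}^0(X)$ is an abelian variety. By the Nishi–Matsumura theorem [Ma], its dimension is at most $h^{1,0}(\widetilde X)=0$. Hence $H^0(X,\mathcal T)=0$.

Since $\mathcal T$ is reflexive, $H^1(X,\mathcal T\otimes L^{-1})=0$ for $m\gg0$. Therefore $H^0(S,\mathcal T|_S)=0$. The normal bundle sequence now shows that $T_bB\to H^1(S,T_S)^G$ is injective.

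*Step 2: a surjectivity statement.* Consider the equivariant exact sequence
$$0\to\Omega^1_S\otimes L^{-1}\to\Omega^2_X|_S\to\omega_S\to0.$$
Twisting by $L$ and by $\omega_S\otimes L$ gives boundary maps
$$\delta_1:H^0(\omega_S\otimes L)\to H^1(\Omega_S^1),\qquad \delta_2:H^0(\omega_S^2\otimes L)\to H^1(\Omega_S^1\otimes\omega_S).$$
They satisfy $\delta_2(\alpha\beta)=\alpha\,\delta_1(\beta)$ for $\alpha\in H^0(\omega_S)$. Put $\mathcal F=\Omega_X^2\otimes\omega_X$. Serre vanishing on $X$ gives $H^1(S,\mathcal F\otimes L^2)=0$, so $\delta_2$ is surjective.

Let $R\subset H^0(S,\omega_S^2\otimes L)^G$ be spanned by the restrictions of the products $\alpha\beta$ with
$$\alpha\in H^0(X,\omega_X\otimes L)^\varepsilon,\qquad\beta\in H^0(X,\omega_X\otimes L^2)^\varepsilon.$$
We claim that
$$\delta_2(R)=H^1(\Omega_S^1\otimes\omega_S)^G.\tag{3}$$

Put $\mathcal A=(\pi_*\omega_X)^\varepsilon$. Writing $\mathcal A$ as a quotient of a sum of copies of some $\mathcal O_Q(-k)$, one sees that
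$$H^0(\mathcal A(m))\otimes H^0(\mathcal A(2m))\to H^0\big((\mathcal A\otimes\mathcal A)(3m)\big)$$
is surjective for $m\gg0$. In (I), Serre vanishing then gives $R=H^0(\omega_S^2\otimes L)$, and (3) follows.

In (II), write $\iota$ locally as $(x,y,z)\mapsto(-x,-y,z)$. The sheaf $\mathcal A$ is generated by $x$ and $y$, so $\mathcal A\otimes\mathcal A$ maps onto $(\pi_*I_Z)^G$. By Serre vanishing and transversality, $R$ consists of all invariant sections vanishing on the finite set $Z\cap S$. Serre vanishing on $X$ and on $Z$ also shows that
$$H^0(X,\mathcal F\otimes L^2)\to H^0(Z\cap S,\ \omega_S^2\otimes L)$$
is surjective. This map factors through $\ker\delta_2$. Taking invariants gives $H^0(\omega_S^2\otimes L)^G=R+(\ker\delta_2)^G$, which proves (3).

*Step 3.* Let $\xi\in H^1(T_S)^G$ be the Kodaira–Spencer class of a vector in the kernel of the differential. Then the contraction $\xi\lrcorner\alpha\in H^1(\Omega_S^1)$ vanishes for every $\alpha\in V_b^{2,0}$. For $\alpha,\beta$ as above, the Serre duality pairing satisfies
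$$\langle\xi,\delta_2(\alpha\beta)\rangle=\pm\int_S(\xi\lrcorner\alpha)\wedge\delta_1(\beta)=0.$$
By (3), $\xi=0$. Step 1 finishes the proof. ∎

In particular $V_b^{1,1}\neq0$. Moreover, by the theorem of the fixed part, **$V$ has infinite monodromy on every algebraic curve in $B$.**

**Lemma 3.4.** *For $m\gg0$, the monodromy of $V$ is Zariski dense in $O(V_{b,\mathbb C})$.*

*Proof.* Fix an equation $s_0$ of a surface $S_0$ in $B$, and consider the affine space
$$A=s_0+H^0(X,I_Z\otimes L)^G.$$
It embeds in the projective linear system. Every $s\in A$ agrees with $s_0$ on $Z$, so its zero scheme can be singular only on $X\setminus Z$. Let $\Delta\subset A$ be the locus of singular members. Then $A\setminus\Delta\subset B$.

For $m\gg0$, the sections of $I_{\pi(Z)}(m)$ separate $2$-jets at any two points of the smooth variety $Q\setminus\pi(Z)$. So the pairs $(s,y)$ with $s$ singular at $y\in Q\setminus\pi(Z)$ form an irreducible variety of dimension $\dim A-1$. The sections with a degenerate singular point, or with two singular points in $Q$, have codimension at least two. Hence $\Delta$ is an irreducible hypersurface, and its general member has exactly one $G$-orbit of singular points, which are nodes.

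The group $\pi_1(A\setminus\Delta)$ is generated by the conjugates of one meridian of $\Delta$. Let $\delta$ be a vanishing cycle of a node. By the Picard–Lefschetz formula, the meridian acts on $V$ as the reflection in a vector $r$. In (I), $r=\delta$ and $r^2=-2$. In (II), $r=\delta-\iota\delta$ and $r^2=-4$.

We show that the orbit of $r$ spans $V$. Let $v\in V$ be orthogonal to this orbit. Then $v$ is invariant under $\pi_1(A\setminus\Delta)$. Let $\mathcal S_A\subset A\times X$ be the universal surface, which is smooth. By the global invariant cycle theorem, $v$ comes from $W_2H^2(\mathcal S_A)$.

The part $\mathcal S'$ of $\mathcal S_A$ over $X\setminus Z$ is an affine bundle over $X\setminus Z$. Its complement $A\times(Z\cap S_0)$ is empty or has codimension two. Thus
$$H^2(\mathcal S_A)=H^2(\mathcal S')=H^2(X\setminus Z).$$
The weight two part of this group is the image of $H^2(\widetilde X)$. So $v$ comes from $H^2(\widetilde X)$, and hence $v=0$.

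The monodromy over $A\setminus\Delta$ is infinite by Lemma 3.3. Theorem 2.2 now gives the result. ∎

Fix $m$ so that Lemmas 3.2–3.4 hold.

## 4. Proof of Theorem 3.1

Since $H^1(\widetilde X)=0$, all of $H^3(\widetilde X)$ is primitive, and cup product polarizes it. Put
$$H=H^3(\widetilde X)^\varepsilon\cap\big(N^1H^3(\widetilde X)\big)^\perp.$$
This sub-Hodge structure is a complement to $(N^1H^3(\widetilde X))^\varepsilon$ in $H^3(\widetilde X)^\varepsilon$, and $H_{\mathbb C}=H^{2,1}\oplus H^{1,2}$. **We suppose $H\ne0$** and derive a contradiction.

Let $M_b\subset H^3(\widetilde X,S_b)^\varepsilon$ be the inverse image of $H$. Since $H^3(S_b)=0$, we have an exact sequence of variations of mixed Hodge structure on $B$:
$$0\to V\to M\to H\to0.\tag{4}$$
Here $H$ is constant. By algebraic de Rham theory, the bundle $M\otimes\mathcal O_B$, its connection, its Hodge filtration and the maps in (4) are algebraic.

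### The monodromy of the extension

**Lemma 4.1.** *No nonzero element of $H$ lifts to a flat global section of $M$.*

*Proof.* Suppose $h\in H$ has such a lift. Choose a line in the linear system that meets $B$, and let $C\subset B$ be a nonempty affine open subset of this line. Let $j:\mathcal S_C\hookrightarrow\widetilde X\times C$ be the universal surface.

Local systems on $C$ have no cohomology in degrees at least two. So, by the Leray spectral sequence, the flat lift comes from a class in $H^3(\widetilde X\times C,\mathcal S_C)$. The image of this class in $H^3(\widetilde X\times C)$ has the form
$$h\otimes1+u,\qquad u\in H^2(\widetilde X)\otimes H^1(C),$$
and is killed by $j^*$.

The class $j^*(h\otimes1)$ lies in $W_3H^3(\mathcal S_C)$. Since $C\subset\mathbb P^1$, the space $H^2(\widetilde X)\otimes H^1(C)$ is pure of weight four. By strictness, its image meets $W_3$ only in zero. Hence $j^*(h\otimes1)=0$. As $\mathcal S_C\to\widetilde X$ is birational, $h\in N^1H^3(\widetilde X)\cap H=0$. ∎

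Let $B'\to B$ be the connected étale double cover parametrizing orientations of the quadratic space $V_{\mathbb C}$. Let $\mathbf G$ be the group of automorphisms of a fibre $M_{\mathbb C}$ that preserve $V_{\mathbb C}$, act on it through $SO(V_{\mathbb C})$, and induce the identity on $H_{\mathbb C}$. Thus
$$\mathbf G=\mathbf U\rtimes SO(V_{\mathbb C}),\qquad\mathbf U=\operatorname{Hom}(H_{\mathbb C},V_{\mathbb C}).$$
Since $\dim V>2p\ge6$, the Lie algebra $\mathfrak{so}(V_{\mathbb C})$ is simple. The group $\mathbf G$ is connected with perfect Lie algebra, so it is sparse.

**Lemma 4.2.** *The monodromy of $M$ over $B'$ is Zariski dense in $\mathbf G$.*

*Proof.* Let $K$ be its Zariski closure. By Lemma 3.4, $K$ maps onto $SO(V_{\mathbb C})$. Hence $K\cap\mathbf U$ is an $SO(V_{\mathbb C})$-submodule of $\mathbf U$. It therefore equals $\operatorname{Hom}(H_{\mathbb C}/H_0,V_{\mathbb C})$ for some subspace $H_0\subset H_{\mathbb C}$.

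On the inverse image of $H_0$ in $M_{\mathbb C}$, the group $K$ acts through its reductive quotient $SO(V_{\mathbb C})$. So each element of $H_0$ has a $\pi_1(B')$-invariant lift. The lift is unique, because $V_{\mathbb C}$ has no invariants. By uniqueness, it is also $\pi_1(B)$-invariant. The space of invariants is defined over $\mathbb Q$, so Lemma 4.1 gives $H_0=0$. ∎

**Lemma 4.3.** *There is a point $b_0\in B'$ with the following property. For every irreducible closed subvariety $T\subset B'$ of positive dimension containing $b_0$, the monodromy of $M$ on the smooth locus of $T$ is Zariski dense in $\mathbf G$.*

*Proof.* Such a $T$ contains an irreducible curve through $b_0$ that meets its smooth locus. So it suffices to treat curves.

Stratifying Hilbert schemes gives countably many families $\mathcal C\to P$ of smooth connected locally closed curves in $B'$ with these properties: each base $P$ is smooth and irreducible, each family is smooth and topologically locally trivial, and every irreducible curve in $B'$ is the closure of a fibre. Choose $b_0$ outside the closures of the images of all the non-dominant maps $\mathcal C\to B'$.

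Now let $\mathcal C\to B'$ be dominant. The image of $\pi_1(\mathcal C)$ has finite index in $\pi_1(B')$, so it is Zariski dense in $\mathbf G$. The fundamental group of a fibre has normal image in $\pi_1(\mathcal C)$. Hence the Zariski closure $K$ of the monodromy of any fibre is normal in $\mathbf G$.

By Lemma 3.3, the image of $K$ in $SO(V_{\mathbb C})$ is infinite. By simplicity, it is all of $SO(V_{\mathbb C})$. Taking commutators with $\mathbf U$, we see that $K$ contains $(g-1)u$ for all $g\in SO(V_{\mathbb C})$ and $u\in\mathbf U$. These elements generate $\mathbf U$. Thus $K=\mathbf G$. ∎

### Noether–Lefschetz equations and one more period

Choose a closed $(2,1)$-form $\eta$ representing a nonzero class in $H^{2,1}$. Let $\mathcal E\subset F^2(M\otimes\mathcal O_{B'})$ be the inverse image of $\mathcal O_{B'}\cdot[\eta]$. This is an algebraic subbundle of rank $p+1$.

On a small ball $D$ around $b_0$, trivialize the local system $M$. Choose a holomorphic frame $\alpha_1,\dots,\alpha_p,\widetilde\eta$ of $\mathcal E$ on $D$, where the $\alpha_i$ span $V^{2,0}$ and $\widetilde\eta$ lifts $[\eta]$. For $\gamma\in M_{b_0,\mathbb C}^\vee$, define
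$$\Psi_\gamma:D\to\mathbb C^{p+1},\qquad \Psi_\gamma(b)=\big(\gamma(\alpha_1(b)),\dots,\gamma(\alpha_p(b)),\gamma(\widetilde\eta(b))\big).$$

**Lemma 4.4.** *If $\gamma$ is rational and $\Psi_\gamma(b)=(0,\dots,0,z)$, then $z\in\Pi_\eta$.*

*Proof.* Extend $\gamma$ to a rational class $\widehat\gamma\in H_3(\widetilde X,S_b)^\varepsilon$. Its boundary lies in $H_2(S_b)^\varepsilon$. This boundary annihilates both the image of $H^2(\widetilde X)$ and $V_b^{2,0}$, so it annihilates $H^{2,0}(S_b)$. By the Lefschetz $(1,1)$ theorem, it is the class of a rational divisor $E$ on $S_b$. We may therefore represent $\widehat\gamma$ by a chain $\Gamma$ with $\partial\Gamma=E$.

Since $\widetilde\eta(b)\in F^2$, it is represented in the relative de Rham complex by a pair $(\eta,\theta)$, where $\theta$ is a smooth $(2,0)$-form on $S_b$. The integral of $\theta$ over $E$ vanishes by type. Hence
$$z=\int_\Gamma\eta-\int_E\theta=\int_\Gamma\eta\in\Pi_\eta.\qquad∎$$

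By (4) and strictness of the Hodge filtration,
$$M_{b_0,\mathbb C}=F^2\oplus\overline{F^2}\oplus V_{b_0}^{1,1}.$$
Since $V_{b_0}^{1,1}\neq0$, there is a nonzero real linear form $\gamma_0$ on $M_{b_0}$ that vanishes on $F^2$. In particular $\Psi_{\gamma_0}(b_0)=0$.

Let $q$ be the quadratic form on $V^\vee$ dual to the intersection form. The restriction $\gamma_0|_V$ corresponds to a nonzero real primitive $(1,1)$-class. By the Hodge index theorem,
$$c:=q(\gamma_0|_V)\ne0.$$

**Proposition 4.5.** *The analytic set $\Psi_{\gamma_0}^{-1}(0)$ has dimension $d-p-1$ at $b_0$.*

*Proof.* For $b\in B'$, let $\mathcal P_b$ be the set of isomorphisms $\varphi:M_{b_0,\mathbb C}\to M_{b,\mathbb C}$ that induce an orientation-preserving isometry on $V$ and the identity on $H$. These sets form an algebraic principal $\mathbf G$-bundle $\mathcal P\to B'$ with a flat connection. Its Galois group is $\mathbf G$, by Lemma 4.2. Consider the algebraic subset
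$$\mathcal N=\{(b,\varphi)\in\mathcal P:\ \gamma_0\circ\varphi^{-1}\text{ vanishes on }\mathcal E_b\}.$$

The map $\varphi\mapsto\gamma_0\circ\varphi^{-1}$ sends $\mathcal P_b$ onto the affine quadric
$$O_b=\{\gamma\in M_{b,\mathbb C}^\vee:\ q(\gamma|_V)=c\}.$$
Indeed, $SO(V_{\mathbb C})$ is transitive on $\{q=c\}$, and $\mathbf U$ is transitive on the extensions to $M$ of a given nonzero linear form on $V$. The fibres of this map are cosets of a stabilizer, so they all have the same dimension.

The annihilator of $\mathcal E_b$ is a linear subspace of codimension $p+1$. It is not contained in $O_b$, because $0\notin O_b$. Its intersection with $O_b$ therefore has codimension at least $p+1$ in $O_b$. Consequently
$$\dim\mathcal N\le d+\dim\mathbf G-p-1.\tag{5}$$

Every irreducible component of the germ of $\Psi_{\gamma_0}^{-1}(0)$ at $b_0$ has dimension at least $d-p-1$. Suppose that some component has dimension at least $d-p$. This number is positive by Lemma 3.2. Parallel transport from $b_0$ lifts the component to a germ $\Sigma$ in a horizontal leaf, and $\Sigma\subset\mathcal N$. By (5),
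$$\dim\mathcal N<\dim\Sigma+\dim\mathbf G.$$
Apply Theorem 2.3 to an irreducible component of $\mathcal N$ containing $\Sigma$. We obtain a subvariety of positive dimension through $b_0$ whose monodromy is not Zariski dense. This contradicts Lemma 4.3. ∎

### End of the proof

By Proposition 4.5, there is a closed ball $\overline{D'}\subset D$ of complex dimension $p+1$, centred at $b_0$, on which $\Psi_{\gamma_0}$ vanishes only at $b_0$. As $\Psi_{\gamma_0}$ is holomorphic, the map
$$\Psi_{\gamma_0}:\partial D'\to\mathbb C^{p+1}\setminus\{0\}$$
has positive degree. Let $2\mu>0$ be the minimum of $|\Psi_{\gamma_0}|$ on $\partial D'$.

Since $\gamma_0$ is real, we can choose a rational $\gamma$ with $|\Psi_\gamma-\Psi_{\gamma_0}|<\mu$ on $\partial D'$. For every $z\in\mathbb C$ with $|z|<\mu$, the map $\Psi_\gamma-(0,\dots,0,z)$ has the same positive degree on $\partial D'$. So it has a zero in $D'$.

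By Lemma 4.4, $\Pi_\eta$ contains the disc $|z|<\mu$. This contradicts Lemma 2.1. Hence $H=0$, and Theorem 3.1 is proved. ∎

## 5. Proofs of Theorems A and B and Corollary C

**Proof of Theorem A.** Property (1) is birationally invariant, by weak factorization and the blow-up formula. By the minimal model program and abundance for threefolds [Ko], $Y$ is birational to a projective terminal threefold $X$ with $K_X\sim_{\mathbb Q}0$. If $h^{1,0}(Y)=0$, we are in situation (I), and Theorem 3.1 applies.

Suppose $h^{1,0}(Y)>0$. By Kawamata [Ka, Theorem 8.3], the Albanese map $X\to A$ is a fibre bundle with connected fibre $F$, and it becomes a product after a finite étale base change. Since $X$ has isolated singularities, $F$ and $X$ are smooth. Since $p_g=0$, we have $\dim A\le2$.

The monodromy on $H^*(F)$ is finite abelian, and a nontrivial rank one local system on $A$ has no cohomology. So the Leray filtration on $H^k(X)$ has graded pieces
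$$H^i(A)\otimes H^{k-i}(F)^{\rm inv}.$$
As $H^1(X)=H^1(A)$, we get $H^1(F)^{\rm inv}=0$. If $F$ is a surface, duality gives $H^3(F)^{\rm inv}=0$ as well.

The Hodge structure $H^2(F)^{\rm inv}$ has type $(1,1)$. This is clear if $F$ is a curve, and follows from $p_g(X)=0$ if $F$ is a surface. Its elements therefore lift to divisor classes on $X$. Also $H^3(A)=H^1(A)\cdot\operatorname{NS}(A)_{\mathbb Q}$, since $\dim A\le2$. Hence
$$H^3(X)=H^1(X)\cdot\operatorname{NS}(X)_{\mathbb Q}\subset N^1H^3(X).\qquad∎$$

Together with the uniruled case, this proves (1) whenever $\kappa(Y)\le0$ and $p_g(Y)=0$.

**Corollary 5.1.** *Let a finite group $G$ act on a Calabi–Yau threefold $X$, nontrivially on $H^{3,0}(X)$. Then $H^3(X)^G\subset N^1H^3(X)$.*

*Proof.* A resolution $Y$ of $X/G$ has $\kappa(Y)\le0$ and $p_g(Y)=0$. So every class in $H^3(X/G)=H^3(X)^G$ vanishes on a dense open subset of $Y$. It then vanishes on dense open subsets of $X/G$ and of $X$. ∎

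**Proof of Theorem B.** If $\sigma=-1$, apply Corollary 5.1. If $\sigma=+1$, apply Theorem 3.1 in situation (II). ∎

**Proof of Corollary C.** Let $f:\mathcal Y\to T$ be the covering family. After cutting down $T$, we may assume that $T$ is smooth and affine of dimension $n-3$, and that $\mathcal Y\to W$ is dominant and generically finite.

Every fibre satisfies (1), and the supporting divisors lie in countably many families. So, after shrinking $T$ and making an étale base change, there is a smooth projective family of possibly disconnected surfaces $g:\mathcal D\to T$ with a $T$-morphism $\mathcal D\to\mathcal Y$ whose Gysin maps
$$R^{j-2}g_*\mathbb Q\to R^jf_*\mathbb Q$$
are surjective for $j=3$. Adding a relative hyperplane section to $\mathcal D$ makes them surjective for all $j\ge3$.

These surjections split, by semisimplicity. Both Leray spectral sequences degenerate, and $H^i(T,R^{n-i}f_*\mathbb Q)=0$ for $i>n-3$. It follows that $H^{n-2}(\mathcal D)\to H^n(\mathcal Y)$ is surjective.

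Thus every class in $H^n(W)$ vanishes on a dense open subset of $\mathcal Y$. After shrinking, that subset is finite étale over an open subset of $W$. Taking traces gives $H^n(W)=N^1H^n(W)$.

If $n=4$, semisimplicity shows that every Hodge class in $H^4(W)$ is the Gysin image of a Hodge class of degree two on a resolution of a divisor. It is therefore algebraic. The other degrees follow from the Lefschetz theorems. ∎

## 6. Zero-cycles

We begin with a standard observation. Let $Y$ be a smooth projective threefold with $b_1=0$, and let $N\subset N^1H^3(Y)$ be a sub-Hodge structure. Choose a divisor $D$ supporting $N$. The orthogonal projector onto $N$ is a Hodge class in $N\otimes N$. By semisimplicity it lifts to a Hodge class in $H^1(\widetilde D)\otimes H^1(\widetilde D)$, which is a divisor class on $\widetilde D\times\widetilde D$. Therefore
$$\text{the projector onto }N\text{ is the class of a rational cycle supported on }D\times D.\tag{6}$$
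By the moving lemma, a correspondence supported on $D\times Y$ acts as zero on $\mathrm{CH}_0(Y)_{\mathbb Q}$. Also, $A_0(Y)$ is torsion-free by Roitman's theorem [Ro].

**Corollary 6.1.** *Let $Y$ be a smooth projective threefold with $\kappa(Y)=0$ and $h^{i,0}(Y)=0$ for all $i>0$. Let $y\in Y$. Then*
$$[\Delta_Y]=[Y\times y]+[\Theta]\quad\text{in }H^6(Y\times Y),$$
*with $\Theta$ a rational cycle supported on $D\times Y$ for some divisor $D$. If homologically trivial self-correspondences of $Y$ are nilpotent, then $\mathrm{CH}_0(Y)=\mathbb Z$.*

*Proof.* The even cohomology of $Y$ is algebraic, and $H^1=H^5=0$. So the decomposition follows from Theorem A and (6). The homologically trivial correspondence $\Delta_Y-Y\times y-\Theta$ acts as the identity on $A_0(Y)_{\mathbb Q}$. If it is nilpotent, this group is zero. ∎

### A criterion that avoids nilpotence

In suitable families, Voisin's spreading method [V4] replaces the nilpotence hypothesis. Here is the version we need.

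Let a finite group $G$ act on a smooth quasi-projective variety $P$. Assume that $\mathrm{CH}^*(P\times P)_{\mathbb Q}$ is spanned by exterior products. This holds for smooth toric varieties and for flag varieties. Let $\mathcal V$ be a $G$-vector bundle on $P$, and let $W\subset H^0(P,\mathcal V)^G$ be a finite-dimensional subspace. Suppose that, over a dense open set $U\subset W$, the zero schemes $X_w$ form a smooth projective family $\mathcal X\to U$ of connected threefolds with $b_1=0$.

Let $\Omega\subset P\times P$ be the open set of pairs $(x,y)$ for which $W\to\mathcal V_x\oplus\mathcal V_y$ is surjective. We impose the following separation condition.

**(S)** For general $w$, the set $(X_w\times X_w)\setminus\Omega$ is contained in the union of the graphs $\Gamma_g$ for $g\in G$, a set $(F\times X_w)\cup(X_w\times F)$ with $F$ closed of dimension at most one, and a closed set of dimension at most two.

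For example, (S) holds for complete intersections of divisors pulled back from very ample linear systems on $P/G$.

**Proposition 6.2.** *Assume (S). Let $\chi:G\to\{\pm1\}$ be a character, and put $e=|G|^{-1}\sum_g\chi(g)g$. Suppose that*
$$0\ne eH^3(X_w)\subset N^1H^3(X_w)\qquad\text{for all }w\in U.$$
*Then $\sum_g\chi(g)g_*$ annihilates $A_0(X_w)$ for every $w\in U$.*

For Calabi–Yau families, Theorem B and Corollary 5.1 supply the inclusion in $N^1$.

*Proof.* Apply (6) to $eH^3(X_w)$. The resulting cycles lie in countably many families, one of which dominates $U$. They can therefore be spread out over a finite étale cover of a dense open set $U'\subset U$. Push forward and divide by the degree of the cover. This gives a rational cycle $\Theta$ of codimension three on $\mathcal X\times_{U'}\mathcal X$. For general $w$, the cycle $\Theta_w$ acts as $e$ on $H^3(X_w)$ and is supported on $D_w\times X_w$ for a divisor $D_w$.

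The part of $\mathcal X\times_{U'}\mathcal X$ lying over $\Omega$ is open in a vector bundle over $\Omega$. So the restriction of $\Theta$ to this part is the pullback of a class on $P\times P$, and hence is a sum of exterior products.

Restrict to a general fibre and use the localization sequence and (S). Three-dimensional cycles supported on $F\times X_w$ or $X_w\times F$ are also sums of exterior products, because
$$\operatorname{Pic}(C\times X_w)=\operatorname{Pic}(C)\oplus\operatorname{Pic}(X_w)$$
for every smooth connected projective curve $C$. We obtain
$$\Theta_w=\sum_g a_g\Gamma_g+(\text{exterior products})\quad\text{in }\mathrm{CH}^3(X_w\times X_w)_{\mathbb Q}.$$

Exterior products act as zero on both $H^3$ and $A_0$. Thus $a=\sum a_gg$ acts as $e$ on $H^3(X_w)$, and as zero on $A_0(X_w)_{\mathbb Q}$. In $\mathbb Q[G]$ we have $ea=\chi(a)e$. Since $eH^3(X_w)\ne0$, we get $\chi(a)=1$. So $e=ea$ annihilates $A_0(X_w)_{\mathbb Q}$ for general $w$.

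The set of $(w,x,y)\in\mathcal X\times_U\mathcal X$ with $e([x]-[y])=0$ in $\mathrm{CH}_0(X_w)_{\mathbb Q}$ is a countable union of closed subsets [V5, Lemma 3.2]. It contains a dense open set, so it is everything. Roitman's theorem gives the integral statement. ∎

### Proof of Theorem D

Write $X=\{f_1=\dots=f_r=0\}\subset\mathbb P^{r+3}$, with degrees $d_i\ge2$ and $\sum(d_i-1)=4$. The possible multidegrees are
$$(5),\quad(2,4),\quad(3,3),\quad(2,2,3),\quad(2,2,2,2),$$
with $b_3=204,\ 180,\ 148,\ 148,\ 132$ respectively.

Since $\operatorname{Pic}(X)=\mathbb Z\,\mathcal O_X(1)$, the involution is linear. So $\mathbb C^{r+4}=E_+\oplus E_-$, with both summands nonzero and $\iota(u,v)=(u,-v)$. We may choose each $f_i$ to be even or odd in $v$. The fixed locus is
$$F=X\cap\big(\mathbb P(E_+)\cup\mathbb P(E_-)\big).$$

**Case 1: $F$ contains a surface.** Then $\iota$ acts by $-1$ on $H^{3,0}(X)$. The fixed surface is ample, so the ramification formula shows that $X/\iota$ is a Fano variety with quotient singularities. It is rationally connected by [Zh]. Hence $1+\iota_*$ annihilates $A_0(X)_{\mathbb Q}$, and therefore $A_0(X)$.

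**Case 2: $F\neq\varnothing$ and $\dim F\le1$.** Let $W_i$ be the space of forms of degree $d_i$ having the same parity in $v$ as $f_i$. Put $W=\bigoplus W_i$, and linearize $\mathcal V=\bigoplus\mathcal O(d_i)$ so that $W$ consists of invariant sections. The fixed loci vary in a smooth proper family over $U$. So Theorem B applies to every smooth member. We check the other hypotheses of Proposition 6.2, with $\chi(\iota)=-\sigma$.

*Nonvanishing.* Suppose $\iota$ acts on $H^3(X)$ by a scalar. It acts trivially on the even cohomology, so the topological Lefschetz formula gives
$$|\chi_{\rm top}(F)|\ge b_3-4\ge128.$$
On the other hand, the Jacobian criterion shows that $X\cap\mathbb P(E_\pm)$, if nonempty, is a transverse complete intersection in $\mathbb P(E_\pm)$ of some of the $f_i$. It consists of at most $16$ points, or is a curve with $|2g-2|\le32$ by adjunction. Thus $|\chi_{\rm top}(F)|\le64$, a contradiction. Both eigenspaces of $H^3(X)$ are therefore nonzero.

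*Condition (S).* Let $x=[u:v]$ and $y=[u':v']$ lie outside $\mathbb P(E_+)\cup\mathbb P(E_-)$, with $y\notin\{x,\iota x\}$.

Suppose first that $([u],[v])\ne([u'],[v'])$. There is a linear form in $u$ alone or in $v$ alone that vanishes at $x$ but not at $y$. Multiplying by general linear forms in $u$ or $v$ gives an element of $W_i$ with the same property. By symmetry, $W_i$ separates $x$ and $y$.

Otherwise $y=[u:tv]$ with $t\ne0,\pm1$. On the line through $x$ and $y$, the space $W_i$ restricts to the span of the monomials $t^j$ with $0\le j\le d_i$ and $j$ of fixed parity. These separate $x$ and $y$, unless $W_i$ is the space of quadrics bilinear in $(u,v)$.

Let $k$ be the number of bilinear quadrics among the $f_i$. If $k=0$, condition (S) follows. In general, the pairs $(x,[u:tv])$ form a variety of dimension $r+4$, and each imposes $2r-k$ conditions on $W$. For general $w$, such pairs in $X_w\times X_w$ form a set of dimension at most $4-r+k$. So (S) also holds if $k\le r-2$.

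Finally, suppose $k\ge\max(1,r-1)$. At most one equation is nonzero on $\mathbb P(E_\pm)$, so $\dim F\le1$ forces $\dim E_\pm\le3$. Hence $X$ has type $(2,4)$, with $\dim E_\pm=3$ and a bilinear quadric. This quadric is smooth. Otherwise it would be singular along a line, which would meet the quartic in a singular point of $X$. Take this smooth quadric as $P$, and take $\mathcal V=\mathcal O_P(4)$. The argument above then gives (S).

Proposition 6.2 now shows that $1-\sigma\iota_*$ annihilates $A_0(X)$.

**Case 3: $F=\varnothing$.** We give a direct argument. At least $\dim E_\pm$ of the equations must be nonzero on $\mathbb P(E_\pm)$, so $r+4\le2r$. It follows that $r=4$, $\dim E_\pm=4$, and $f_i=q_i(u)+q_i'(v)$. By the residue formula, $\iota$ acts trivially on $H^{3,0}(X)$.

Consider the smooth ninefold
$$\mathcal Q=\Big\{(x,t)\in\mathbb P^7\times\mathbb P^3:\ \sum t_if_i(x)=0\Big\}$$
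and the inclusion $j:X\times\mathbb P^3\hookrightarrow\mathcal Q$. The normal bundle of $j$ restricts to $\Omega^1_{\mathbb P^3}(1)$ on each $\{x\}\times\mathbb P^3$, and this bundle has $c_3=-1$. By the self-intersection formula, the equivariant map
$$\mathrm{CH}_0(X)\to\mathrm{CH}_3(\mathcal Q),\qquad z\mapsto j_*(z\times\mathbb P^3),$$
has left inverse $-\mathrm{pr}_{X*}j^*$. It therefore suffices to show that $\iota$ acts trivially on $\mathrm{CH}_3(\mathcal Q)_{\mathbb Q}$.

Filter this group by the dimension of the image of a cycle in $\mathbb P^3$. The graded pieces are quotients of sums of groups $\mathrm{CH}_i(\mathcal Q_t)_{\mathbb Q}$, where $t$ is a scheme point of $\mathbb P^3$ and $i\le3$. Each of these injects into the corresponding group of the geometric fibre, a quadric in $\mathbb P^7$.

If that quadric is smooth, $\iota$ belongs to its special orthogonal group, which is connected and acts trivially on Chow groups. If it is singular, it is a cone, and its rational Chow groups in dimensions $i\le3$ are one-dimensional and detected by degree. So $\iota$ acts trivially on every graded piece. Since $\iota$ has finite order, it acts trivially on $\mathrm{CH}_3(\mathcal Q)_{\mathbb Q}$. Roitman's theorem completes the proof. ∎
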